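\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\bfu{{\mathbf u}}
\newcommand\bfz{{\mathbf z}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\dgv{\delta_{\text{\rm GV}}}
\DeclareMathOperator{\ex}{ex}
\renewcommand\epsilon{\varepsilon}

\begin{document}
\title[Expander codes and the Gilbert--Varshamov redundancy]
{Expander codes with redundancy of the Gilbert--Varshamov order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study high-rate codes defined on bipartite graphs. A constructive family
of binary codes of relative distance $\delta$ and rate
$1-O(\delta\log(1/\delta))$ is presented that can be encoded, and decoded up
to half this distance, in linear time. The redundancy is within an absolute
constant factor of the Gilbert--Varshamov and Hamming bounds. Earlier
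constructive linear-time families did not go beyond the Blokh--Zyablov bound,
whose redundancy is of order $\delta\log^2(1/\delta)$.

Over an alphabet of size polynomial in $1/\delta$ the same construction has
rate $1-(1+\epsilon)\delta$, which is nearly the Singleton bound.
The codes are systematic and nonlinear.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
Codes obtained by placing short local constraints on the vertices of a graph
go back to Gallager \cite{gal63} and Tanner \cite{tan81}. Sipser and Spielman
\cite{sip96} showed that an expanding graph makes such a code asymptotically
good and decodable in linear time, and Spielman \cite{spi96} obtained
linear-time encoding as well. The distance of these codes was at first
estimated by a product of the distances of the local codes. Barg and Z\'emor
\cite{bar06} showed that this is not the limit. Random bipartite-graph codes
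of low rate meet the Gilbert--Varshamov (GV) bound, and there are constructive
families whose distance exceeds the product, or Zyablov, bound \cite{zya71} at
every rate. Their work raises the question of how close a \emph{constructive}
code on a graph can come to the GV bound.

At low rates, Ta-Shma \cite{tas17} used walks on expanders to come within a
subpolynomial factor of the GV rate; see also \cite{hsi26}. This paper is
about high rates, where the natural quantity is the redundancy $1-R$ as a
function of the relative distance $\delta\to0$. For binary codes the GV bound
gives $1-R=h(\delta)\sim\delta\log(1/\delta)$, and by the Hamming bound no
code does better by more than a factor of about two. The Zyablov bound and the
bounds of \cite{bar06} give a redundancy of order $\sqrt\delta$, up to
logarithmic factors. Multilevel constructions reach the Blokh--Zyablov bound
\cite{blo82},
\begin{equation}\label{eq:bz}
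  1-R=h(\delta)+\delta\int_0^{1-h(\delta)}\frac{dx}{\dgv(x)}
  \sim\frac{\ln2}{2}\,\delta\log^2\frac1\delta ,
\end{equation}
and they can do so with linear-time decoding \cite{gur05,bar05}. To our
knowledge, no constructive family with linear-time decoding has improved on
the order of (\ref{eq:bz}). The order $\delta\log(1/\delta)$ is attained by
codes on \emph{random} graphs \cite{gal63,sip96}, for which no efficient test
of the required expansion is known. It is also attained by subfield subcodes
of algebraic-geometry codes \cite{kat89}, for which no linear-time algorithms
are known.

There is a similar gap over large alphabets. Algebraic-geometry codes
\cite{tsf82} have redundancy $(1+\epsilon)\delta$ over an alphabet of size
polynomial in $1/\delta$. The nearly MDS expander codes of Guruswami and Indyk
\cite{gur05} and of Roth and Skachek \cite{rot06} need an alphabet exponential
in a power of $1/\delta$ to achieve the same.

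\subsection{Reducing the redundancy of expander codes}
We close both gaps up to constants. For every $\epsilon>0$ there is a constant
$K=K(\epsilon)$ such that, over any alphabet of size $q\ge2$, we obtain a
constructive family of codes of rate
\begin{equation}\label{eq:main}
   R\ \ge\ 1-(1+\epsilon)\delta-K\,\delta\log_q\frac1\delta ,
\end{equation}
provided that the right-hand side is at least $1/2$. The codes are encoded in
time $O(N)$, where $N$ is the length, and any $\delta N/2$ errors are
corrected in time $O(N)$ (Theorem~\ref{th:main}). For comparison, the GV bound
is
$$
  R=1-h_q(\delta)=1-\delta-\delta\log_q\frac1\delta-O\Big(\frac{\delta}{\log q}\Big).
$$
Thus (\ref{eq:main}) has the first term of the GV redundancy up to a factor
$1+\epsilon$ and the second up to a constant factor. In particular the binary
codes have redundancy $O(\delta\log(1/\delta))$, and they surpass the
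Blokh--Zyablov bound by an unbounded factor as $R\to1$.

Here is one way to see where the square in (\ref{eq:bz}) comes from, and how
we remove it. The channel can concentrate its errors so as to overload some of
the local decoders. For almost every bit to be seen mostly by decoders that
are not overloaded, each bit must take part in about $\log(1/\delta)$ local
constraints. Each of those constraints spends about $\log(1/\delta)$ check
bits on locating each error. Our local decoders do not locate the errors. Each
of them recovers only a \emph{deliberately distorted} copy of its data, chosen
by the encoder from a sparse codebook, and this costs a constant number of
check bits per error. A distorted copy has far more wrong positions than the
received word. However, these positions are chosen by the encoder and not by
the channel, and the encoder can arrange that no position is wrong in more
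than a small share of the copies. A vote among the copies then recovers the
data.

Several ingredients are borrowed. Quantizing a word and then hashing the
result is the method of Wyner and Ziv \cite{wyn76} for source coding with side
information. Distributing the parts of a symbol along the edges of an expander
is due to Alon, Edmonds and Luby \cite{alo95}, and was developed for error
correction in \cite{gur05}. Letting the encoder select a hash function that
suits its own input is familiar from syndrome compression \cite{sim20}. The
distortions are balanced by the multiplicative weights rule \cite{aro12}. What
appears to be new is the use of several quantized copies to protect a code on
a graph against worst-case errors.

We do not reach the GV bound itself. The constant $K$ is very large, so for
binary codes the gain over (\ref{eq:bz}) appears only at rates extremely close
to 1. If polynomial time suffices, the codes of \cite{kat89} have a better
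constant. Finally, our codes are not linear.

Section~\ref{sect:prelim} describes the graph and an auxiliary outer code. The
local codes are chosen in Section~\ref{sect:local}, and the bound
(\ref{eq:main}) is proved in Section~\ref{sect:main}.
Section~\ref{sect:complexity} compares the result with other code families.

\section{Preliminaries}\label{sect:prelim}
Logarithms without a subscript are binary, $h$ and $h_q$ are the binary and
$q$-ary entropy functions, $\dgv(x)=h^{-1}(1-x)$, $d(\cdot,\cdot)$ is the
Hamming distance, and $[q]=\{0,\dots,q-1\}$. A code is \emph{systematic} if
its codewords consist of the message followed by check symbols. A family of
codes is \emph{constructive} if its encoder and decoder can be produced
deterministically in time polynomial in the length. Time is measured on a
random access machine with unit-cost operations on words of logarithmic
length. All parameters other than the length are fixed, and the constants in
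the running times may depend on them.

\subsection{The bipartite graph}\label{sec:graph}
Let $H_s$ be the Margulis graph on ${\mathbb Z}_s^2$. It is an $8$-regular
multigraph on $m=s^2$ vertices, given by eight explicit affine permutations.
Apart from the simple eigenvalue $8$, all its eigenvalues have absolute value
at most $5\sqrt2$ \cite[Thm.~8.2]{hoo06}.

Given an integer $\Delta$, define a bipartite multigraph $G=(V_0\cup V_1,E)$
as follows. The right part $V_1$ is the vertex set of $H_s$. The left part
$V_0$ is the set of walks $(w_1,\dots,w_\Delta)$ in $H_s$, a walk being
specified by $w_1$ and a sequence of $\Delta-1$ of the eight permutations. For
$1\le c\le\Delta$, the edge $(v,c)$ joins the walk $v$ to its $c$th vertex.
Thus $|V_0|=n=8^{\Delta-1}m$, the left degree is $\Delta$, the right degree is
$\Delta_1=8^{\Delta-1}\Delta$, and $n\Delta=m\Delta_1$. We fix an ordering of
the set $E(w)$ of edges at each $w\in V_1$. For $v\in V_0$ and $T\subset V_1$,
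let $\deg_T(v)$ be the number of edges from $v$ to $T$.

We use the Chernoff bound for expander walks \cite{gil98} in the form given by
Healy \cite{hea08}. Consider a regular graph whose nontrivial normalized
eigenvalues are at most $\lambda$ in absolute value, and a random walk on it
with $\Delta$ vertices and a uniform starting point. The number of visits to a
given set deviates from its mean by $\eta\Delta$ or more with probability at
most $2e^{-\eta^2(1-\lambda)\Delta/4}$. Since $1-5\sqrt2/8>1/9$, we have the
following.

\begin{lemma}\label{lem:sampler}
Let $T\subset V_1$, $|T|=\tau m$, and $\eta>0$. At most
$2e^{-\eta^2\Delta/36}n$ vertices $v\in V_0$ satisfy
$\deg_T(v)>(\tau+\eta)\Delta$.
\end{lemma}

The next lemma says that errors placed on the left vertices are spread almost
evenly over the right ones.

\begin{lemma}\label{lem:load}
Let $0<\kappa,\rho<1$ and $M>0$, and suppose that
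$\mu:=2e^{-\kappa^4\Delta/144}\le\kappa^2\rho/6$. Let $(t_v)_{v\in V_0}$ be
numbers with $0\le t_v\le3M$ and $\sum_vt_v\le\rho nM$. Call a vertex
$w\in V_1$ \emph{overloaded} if
$$
   \sum_{(v,c)\in E(w)}t_v>(1+\kappa)\rho\Delta_1M .
$$
Then all but at most $\mu n$ vertices of $V_0$ have at most $2\kappa\Delta$
edges to overloaded vertices.
\end{lemma}
\begin{proof}
Let $T$ be the set of overloaded vertices, $|T|=\tau m$, and put
$\eta=\kappa^2/2$. By Lemma~\ref{lem:sampler}, $\deg_T(v)\le(\tau+\eta)\Delta$
for all but $\mu n$ vertices $v$. Summing the loads of the vertices of $T$ and
using $m\Delta_1=n\Delta$, we get
$$
  \tau(1+\kappa)\rho n\Delta M\le\sum_{v\in V_0}t_v\deg_T(v)
  \le(\tau+\eta)\rho n\Delta M+3\mu n\Delta M .
$$
Hence $\kappa\tau\le\eta+3\mu/\rho\le\kappa^2$, and so
$\tau+\eta\le2\kappa$.
\end{proof}

\subsection{The outer code}
Our main construction will leave a tiny fraction of the symbols in error. To
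correct them, the basic bipartite-graph code and its product bound are
sufficient. The argument below is that of \cite{sip96,zem01}, applied to a
coset of the code. We also use Spielman's theorem \cite{spi96}: there are
absolute constants $\gamma,c>0$ and, for every large $\ell$, a constructive
binary code with $\ell$ message bits and length at most $c\ell$ that is
encoded, and decoded from any $\gamma\ell$ errors, in time $O(\ell)$.

\begin{lemma}\label{lem:outer}
There is an absolute constant $c_0$ with the following property. For every
$q\ge2$, every $0<\nu\le1/32$ and all large $k$, there is a constructive
systematic $q$-ary code with $k$ message symbols and at most $c_0\nu^{1/4}k$
check symbols that is encoded, and decoded from any $\nu k$ errors, in time
$O(k)$.
\end{lemma}
\begin{proof}
Put $\delta_0=\sqrt{8\nu}\le1/2$. We first attach to every $x\in\{0,1\}^k$ a
short syndrome from which $x$ can be recovered, given any word at distance at
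most $\nu k$ from $x$.

Take a power of a Margulis graph whose normalized nontrivial eigenvalues are
at most $\lambda=\delta_0/8$ in absolute value. Let $D$ be its degree and $m'$
its number of vertices, chosen so that $k\le m'D\le2k$. Write $x$, padded with
zeros, on the edges of its bipartite double cover. Fix a binary linear code of
length $D$, distance greater than $\delta_0D$ and redundancy at most
$h(\delta_0)D$, and record the syndrome of the subword at each of the $2m'$
vertices. Since $h(y)\le2\sqrt y$, this takes at most
$4h(\delta_0)k\le8\sqrt{\delta_0}\,k$ bits.

The decoder works on the two parts of the graph alternately. At each vertex it
replaces the current subword by a nearest word with the recorded syndrome. Let
$S_i$ be the set of vertices treated in round $i$ whose subword is wrong after
that round. Each of them had more than $\delta_0D/2$ wrong edges before the
round, so $|S_1|\le\delta_0m'/4$. For $i\ge2$ these wrong edges all come from
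$S_{i-1}$, and the expander mixing lemma gives
$$
  \frac{\delta_0}2|S_i|\le\frac{|S_{i-1}||S_i|}{m'}
      +\lambda\sqrt{|S_{i-1}||S_i|}.
$$
By induction $|S_i|\le(4\lambda/\delta_0)^2|S_{i-1}|=|S_{i-1}|/4$, so the
decoder converges to $x$. From the third round on, a vertex needs to be
visited only if one of its edges changed in the previous round. Round $i+1$
then visits at most $D^2|S_{i-1}|$ vertices, and the total time is $O(k)$.

For a $q$-ary message, compute this syndrome for each of its
$\lceil\log q\rceil$ bit planes. Since
$\lceil\log q\rceil\le2\lfloor\log q\rfloor$, all the syndromes fit into
$\lfloor\log q\rfloor$ rows of length
$\ell=\lceil k\max(16\sqrt{\delta_0},\nu/\gamma)\rceil$. Encode every row with
Spielman's code and take the columns of the resulting array as check symbols.
Each row is recovered from any $\nu k$ errors, and then so is each bit plane.
The number of check symbols is $O(\nu^{1/4}k)$ with an absolute constant.
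\end{proof}

\section{Random choice of the local codes}\label{sect:local}
We need three local objects: a code for individual symbols, a quantizer for
the edges, and a table of labels for the right vertices. Their sizes do not
depend on the code length. It is therefore enough to prove that they exist,
since they can then be found by exhaustive search.

\subsection{Parameters}\label{sec:param}
Fix $\kappa$ such that $1/\kappa$ is an integer and $1/\kappa\ge100$. Put
$$
  \theta=2^{-1-2/\kappa},\qquad a=3/\kappa^2,\qquad b=(1+8\kappa)a,
  \qquad \Gamma=\{0,1\}^a,\qquad\Sigma=\{0,1\}^b .
$$
Both $a$ and $b$ are integers, and $\log(1/\theta)\le\kappa a$. We regard
$\Gamma$ and $\Sigma$ as alphabets and call their elements \emph{letters}.
Distances between words over them count letters. Given an alphabet size $q$
and an error fraction $0<\rho\le1/2$, put
$$
  \Delta=\lfloor(\log q)/a\rfloor,\qquad M=2^\Delta,\qquad
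  \mu=2e^{-\kappa^4\Delta/144}.
$$
We assume that $\Delta\ge K_1\log(1/\rho)$, where $K_1=K_1(\kappa)$ is large
enough for this to imply
\begin{gather}
   \Delta\ge b+\log(\Delta+1),\label{eq:P1}\\
   10\Delta\le\kappa\rho M,\label{eq:P2}\\
   \mu\le\kappa^2\rho/6,\qquad c_0(2\mu)^{1/4}\le\kappa\rho.\label{eq:P3}
\end{gather}
Since $\log(1/\rho)\ge1$, one can take $K_1=O(\kappa^{-4}\log(1/\kappa))$. By
(\ref{eq:P1}), $\theta M$ is an integer and $\theta M\ge4$.

\begin{lemma}\label{lem:A}
There is a map $A:[q]\to\Sigma^\Delta$ such that $d(A(x),A(x'))>6\kappa\Delta$
whenever $x\ne x'$.
\end{lemma}
\begin{proof}
A ball of radius $6\kappa\Delta$ in $\Sigma^\Delta$ has at most
$2^{\Delta+6\kappa b\Delta}$ points. Since
$(1-6\kappa)b\ge(1+\kappa)a\ge a+2$, the greedy procedure finds at least
$2^{(a+1)\Delta}$ words at pairwise distances greater than $6\kappa\Delta$.
Finally, $2^{(a+1)\Delta}\ge2^{a(\Delta+1)}>q$ because $\Delta\ge a$.
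\end{proof}

\subsection{The quantizer}
The next lemma is the central one. Part (a) says that each additional unit of
distance enlarges the list of nearby codewords by a constant factor, whereas
in the whole space $\Sigma^M$ the factor would be of order $M$. Part (b) says
that the quantization errors of $\Delta$ words can be kept apart.

\begin{lemma}\label{lem:Q}
There is a set $\cQ\subset\Sigma^M$ with the following properties.
\begin{enumerate}
\item[(a)] For every $u\in\Sigma^M$ and every integer $r\ge0$,
$$
   |\{z\in\cQ:\ d(u,z)\le\theta M+r\}|\le M^4\,2^{(1+9\kappa)ar}.
$$
\item[(b)] For any $u_1,\dots,u_\Delta\in\Sigma^M$ there are
$z_1,\dots,z_\Delta\in\cQ$ such that $d(u_c,z_c)=\theta M$ for all $c$, and
for every coordinate $j$,
$$
   |\{c:\ z_c(j)\ne u_c(j)\}|\le\kappa\Delta .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_i=\binom Mi(2^b-1)^i$ be the size of a sphere of radius $i$, and let
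$S=S_{\theta M}$. Note that $S\ge\binom M4\ge2\Delta M$. Include each word of
$\Sigma^M$ in $\cQ$ independently with probability $p=2\Delta M/S$.

The ratio $S_{i+1}/S_i=(M-i)(2^b-1)/(i+1)$ is at least 1 for $i<\theta M$. For
$i\ge\theta M$ it is at most $2^b/\theta\le2^{(1+9\kappa)a}$. Hence a ball of
radius $\theta M+r$ contains on average at most
$$
   p(M+1)S\,2^{(1+9\kappa)ar}\le M^3\,2^{(1+9\kappa)ar}
$$
words of $\cQ$. A sum of independent indicator variables reaches a value $y$
that is at least six times its mean with probability at most $2^{-y}$. It is
enough to consider $r\le M$. Therefore (a) fails with probability at most
$2^{bM}(M+1)2^{-M^4}<1/2$.

Put $\Lambda=1/(2\theta)=2^{2/\kappa}$. We claim that with probability greater
than $1/2$, for every $u\in\Sigma^M$ and every
$(n_1,\dots,n_M)\in\{0,\dots,\Delta\}^M$ there is a word $z\in\cQ$ with
\begin{equation}\label{eq:hit}
   d(u,z)=\theta M,\qquad
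   \sum_{j:\,z(j)\ne u(j)}\Lambda^{n_j}\le2\theta\sum_{j=1}^M\Lambda^{n_j}.
\end{equation}
Indeed, a uniformly random word on the sphere of radius $\theta M$ around $u$
differs from $u$ in any given coordinate with probability $\theta$. By
Markov's inequality, at least $S/2$ words satisfy (\ref{eq:hit}). The set
$\cQ$ misses all of them with probability at most $e^{-pS/2}=e^{-\Delta M}$.
By (\ref{eq:P1}) there are at most $2^{bM}(\Delta+1)^M\le2^{\Delta M}$ choices
of $u$ and $(n_j)$, and $(2/e)^{\Delta M}<1/2$. This proves the claim. Fix a
set $\cQ$ for which both (a) and the claim hold.

To prove (b), choose $z_1,\dots,z_\Delta$ in turn. At step $c$, let $n_j$ be
the number of indices $c'<c$ with $z_{c'}(j)\ne u_{c'}(j)$, and take $z_c$
satisfying (\ref{eq:hit}) with $u=u_c$. The sum $\sum_j\Lambda^{n_j}$ is
initially $M$, and each step multiplies it by at most
$1+2\theta(\Lambda-1)\le2$. At the end, $\Lambda^{n_j}\le2^\Delta M=2^{2\Delta}$
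for every $j$, that is, $n_j\le\kappa\Delta$.
\end{proof}

\subsection{The labels}
A right vertex will deal with tuples $\bfu=(u_1,\dots,u_{\Delta_1})$ of words
of $\Sigma^M$ and tuples $\bfz\in\cQ^{\Delta_1}$. Define the \emph{excess} of
$\bfz$ relative to $\bfu$ as
$$
   \ex(\bfu,\bfz)=\sum_{e=1}^{\Delta_1}\max\{0,\ d(u_e,z_e)-\theta M\}.
$$
Writing $d(\bfu,\bfu')=\sum_ed(u_e,u'_e)$, we have by the triangle inequality
\begin{equation}\label{eq:lip}
   |\ex(\bfu,\bfz)-\ex(\bfu',\bfz)|\le d(\bfu,\bfu').
\end{equation}
Put
$$
   F=\lfloor(1+\kappa)\rho\Delta_1M\rfloor,\qquad
   L=\lceil(2+24\kappa)\rho M\rceil,\qquad I=2b\Delta_1M+1 .
$$
By (\ref{eq:P2}) we have $L\le(2+25\kappa)\rho M\le2M$.

\begin{lemma}\label{lem:B}
There is a table of words $B(\bfz,i)\in\Gamma^{\Delta_1L}$, indexed by
$\bfz\in\cQ^{\Delta_1}$ and $1\le i\le I$, with the following property. For
every $\bfu$ and every $\bfz$ there is an index $i$ such that
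\begin{equation}\label{eq:sep}
   \ex(\bfu,\bfz')+d\big(B(\bfz,i),B(\bfz',i')\big)>2F
   \qquad\text{for all }\bfz'\ne\bfz\text{ and all }i'.
\end{equation}
\end{lemma}
\begin{proof}
Choose the words of the table independently and uniformly. Fix $\bfu$ and
$\bfz$, and condition on all the words $B(\bfz',i')$ with $\bfz'\ne\bfz$. We
count the values of $B(\bfz,i)$ that violate (\ref{eq:sep}).

Let $0\le f\le2F$. An excess $f$ can be divided among the $\Delta_1$
components in at most $(M+1)^{\Delta_1}\le M^{2\Delta_1}$ ways. By
Lemma~\ref{lem:Q}(a), at most $M^{6\Delta_1}2^{(1+9\kappa)af}$ tuples $\bfz'$
therefore have $\ex(\bfu,\bfz')=f$. Each such tuple excludes $I$ balls of
radius $2F-f$, and each ball has at most $2^{\Delta_1L+a(2F-f)}$ points. The
number $X$ of excluded values thus satisfies
$$
   X\le I(2F+1)\,M^{6\Delta_1}\,2^{\Delta_1L}\,2^{2(1+9\kappa)aF}.
$$
We have $2I(2F+1)\le18b\Delta_1^2M^2\le M^{4\Delta_1}$. Using (\ref{eq:P2})
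and $\kappa a\ge1$, we obtain
\begin{align*}
   \frac{\log(2X)}{\Delta_1}
   &\le10\Delta+L+2(1+9\kappa)(1+\kappa)a\rho M\\
   &\le a\big(\kappa L+(2+21\kappa+18\kappa^2)\rho M\big)\ \le\ aL .
\end{align*}
The last step holds because $(1-\kappa)(2+24\kappa)\ge2+21\kappa+18\kappa^2$
for $\kappa\le1/42$.

So at most half of $\Gamma^{\Delta_1L}$ is excluded. The words
$B(\bfz,1),\dots,B(\bfz,I)$ are independent of the conditioning and of one
another, so they are all excluded with probability at most $2^{-I}$. There are
at most $2^{2b\Delta_1M}<2^I$ pairs $(\bfu,\bfz)$, and the lemma follows.
\end{proof}

The index $i$ will not be transmitted. This is why (\ref{eq:sep}) is required
for all $i'$.

\section{The codes and their distance}\label{sect:main}
\subsection{Code construction}
We keep the parameters of Section~\ref{sec:param} and use the graph $G$ of
Section~\ref{sec:graph}. Since $2^{a\Delta}\le q$, we may identify
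$\Gamma^\Delta$ with a subset of $[q]$. A message of $k$ symbols of $[q]$ is
encoded in four steps.

\begin{enumerate}
\item \emph{Outer code.} Apply Lemma~\ref{lem:outer} with $\nu=2\mu$. By
(\ref{eq:P3}) the resulting word has length $k_1\le(1+\kappa\rho)k$. Choose
the smallest $s$ for which $nM\ge k_1$. Consecutive values of $n$ have ratio
tending to 1, so $nM\le(1+\kappa)k$ for large $k$. Pad the word with zeros to
length $nM$ and cut it into blocks $x_v\in[q]^M$, $v\in V_0$.

\item \emph{Left vertices.} For each edge $(v,c)$, let $u_{v,c}\in\Sigma^M$ be
the word whose $j$th letter is the $c$th letter of $A(x_v(j))$. Apply
Lemma~\ref{lem:Q}(b) to $u_{v,1},\dots,u_{v,\Delta}$ to obtain words
$z_{v,1},\dots,z_{v,\Delta}\in\cQ$.

\item \emph{Right vertices.} For $w\in V_1$, let $\bfu_w$ and $\bfz_w$ be the
tuples of the words $u_{v,c}$ and $z_{v,c}$ over the edges $(v,c)\in E(w)$.
Note that $\ex(\bfu_w,\bfz_w)=0$. Take the first index $i$ for which
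(\ref{eq:sep}) holds with $\bfu=\bfu_w$ and $\bfz=\bfz_w$, and call
$B_w=B(\bfz_w,i)$ the \emph{label} of $w$. Cut the label into $\Delta_1$
segments of $L$ letters and place one segment on each edge of $E(w)$.

\item \emph{Check symbols.} The $\Delta$ edges at a vertex $v\in V_0$ now
carry $\Delta$ segments. For $1\le j\le L$, their $j$th letters form an
element of $\Gamma^\Delta\subset[q]$. These $L$ elements are the check symbols
of $v$.
\end{enumerate}

The codeword consists of the outer codeword of length $k_1$, followed by the
$nL$ check symbols. The padding and the words $u_{v,c}$ and $z_{v,c}$ are not
transmitted. The code is systematic, and its length $N$ satisfies
\begin{equation}\label{eq:red}
   N-k\le\kappa\rho k+(2+25\kappa)(1+\kappa)\rho k\le(2+29\kappa)\rho k .
\end{equation}

\subsection{Decoding}
The decoder restores the padding and replaces any of the $nL$ received check
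symbols that lies outside $\Gamma^\Delta$ by a fixed element of
$\Gamma^\Delta$. This creates no new errors. From the received blocks it forms
the tuples $\bfu'_w$ as in steps 2 and 3. From the received check symbols it
reassembles words $B'_w\in\Gamma^{\Delta_1L}$. It then makes three passes.

\begin{enumerate}
\item At each $w\in V_1$, find a pair $(\bfz',i')$ that minimizes
\begin{equation}\label{eq:cost}
    \ex(\bfu'_w,\bfz')+d\big(B'_w,B(\bfz',i')\big),
\end{equation}
and write the components of $\bfz'$ on the edges of $E(w)$. Denote the word
written on the edge $(v,c)$ by $\hat z_{v,c}$.

\item For each $v\in V_0$ and $1\le j\le M$, let $\hat x_v(j)$ be a symbol
$x\in[q]$ for which $A(x)$ is nearest to
$(\hat z_{v,1}(j),\dots,\hat z_{v,\Delta}(j))$.

\item Remove the padding from $(\hat x_v)_{v\in V_0}$ and decode the outer
code.
\end{enumerate}

Suppose that at most $\rho k$ errors have occurred. Let $t_v$ be the number of
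errors among the block $x_v$ and the check symbols of $v$. Then
$t_v\le M+L\le3M$ and $\sum_vt_v\le\rho nM$. By (\ref{eq:P3}),
Lemma~\ref{lem:load} applies to these numbers.

\begin{lemma}\label{lem:right}
If $w\in V_1$ is not overloaded, then the first pass finds $\bfz'=\bfz_w$.
\end{lemma}
\begin{proof}
An error in the block $x_v$ changes at most one letter of each word $u_{v,c}$.
An error in a check symbol of $v$ changes at most one letter of the segment on
each edge $(v,c)$. The load of $w$ is an integer, and therefore
$$
   d(\bfu_w,\bfu'_w)+d(B_w,B'_w)\le\sum_{(v,c)\in E(w)}t_v\le F .
$$
By (\ref{eq:lip}) and $\ex(\bfu_w,\bfz_w)=0$, the expression (\ref{eq:cost})
is at most $F$ for the pair used by the encoder. Hence it is at most $F$ for
the minimizing pair $(\bfz',i')$. Applying (\ref{eq:lip}) again, together with
the triangle inequality, we get
\begin{multline*}
   \ex(\bfu_w,\bfz')+d\big(B_w,B(\bfz',i')\big)\\
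   \le\ex(\bfu'_w,\bfz')+d\big(B'_w,B(\bfz',i')\big)
      +d(\bfu_w,\bfu'_w)+d(B_w,B'_w)\le2F .
\end{multline*}
By (\ref{eq:sep}), this is possible only if $\bfz'=\bfz_w$.
\end{proof}

\begin{lemma}\label{lem:left}
After the second pass, $\hat x_v=x_v$ for all but at most $\mu n$ vertices
$v\in V_0$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:load} and \ref{lem:right}, for all but $\mu n$ vertices $v$
we have $\hat z_{v,c}\ne z_{v,c}$ for at most $2\kappa\Delta$ values of $c$.
Take such a vertex and any coordinate $j$. By Lemma~\ref{lem:Q}(b),
$z_{v,c}(j)\ne u_{v,c}(j)$ for at most $\kappa\Delta$ values of $c$. Since
$(u_{v,c}(j))_c=A(x_v(j))$, the word $(\hat z_{v,c}(j))_c$ lies within
distance $3\kappa\Delta$ of $A(x_v(j))$. By Lemma~\ref{lem:A}, $A(x_v(j))$ is
the unique nearest word in the image of $A$.
\end{proof}

Thus at most $\mu nM\le2\mu k$ symbols of the outer codeword are wrong after
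the second pass, and the third pass recovers the message.

Apart from the outer code, the encoder and the decoder perform one computation
of bounded size at each vertex of $G$. The graph has bounded degrees and can
be listed in time $O(k)$. Both algorithms therefore run in time $O(k)$.

Given $0<\epsilon\le1$, take $1/\kappa=\lceil100/\epsilon\rceil$ and
$K_0=a(K_1+1)$. Then $q\ge\rho^{-K_0}$ implies $\Delta\ge K_1\log(1/\rho)$.
Together with (\ref{eq:red}), this proves the following.

\begin{theorem}\label{th:large}
For every $0<\epsilon\le1$ there is a constant
$K_0=O(\epsilon^{-6}\log(2/\epsilon))$ with the following property. Let
$0<\rho\le1/2$ and $q\ge\rho^{-K_0}$. For all large $k$ there is a
constructive systematic $q$-ary code with $k$ message symbols and at most
$(2+\epsilon)\rho k$ check symbols that is encoded, and decoded from any
$\rho k$ errors, in time $O(k)$.
\end{theorem}

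By the Singleton bound, correcting $t$ errors requires at least $2t$ check
symbols. By the Hamming bound, it is possible to correct $\rho k$ errors with
$O(\rho k)$ check symbols only if $q\ge\rho^{-\Omega(1)}$. So the number of
check symbols is optimal up to $\epsilon$, and the alphabet size is optimal up
to the exponent.

\subsection{Binary codes and other small alphabets}
A systematic code can be moved to a smaller alphabet at no cost in the message
part. This standard observation gives our main result.

\begin{theorem}\label{th:main}
For every $0<\epsilon\le1$ there is a constant $K$ with the following
property. Let $q\ge2$ and $0<\delta\le1/2$, and suppose that
$$
   R^*:=1-(1+\epsilon)\delta-K\delta\log_q\frac1\delta\ \ge\ \frac12 .
$$
Then there is a constructive family of systematic $q$-ary codes of rate at
least $R^*$, one for each large message length, such that the code of length
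$N$ is encoded, and decoded from any $\delta N/2$ errors, in time $O(N)$. In
particular its minimum distance is greater than $\delta N-1$.
\end{theorem}
\begin{proof}
Let $0<\rho\le1/2$ and $q_0=\lceil\rho^{-K_0}\rceil\le\rho^{-K_0-1}$. If
$q\ge q_0$, use Theorem~\ref{th:large} directly. Otherwise take the $q_0$-ary
code of Theorem~\ref{th:large} and restrict its message symbols to
$[q]\subset[q_0]$. Write each check symbol as a string of
$\lceil\log_qq_0\rceil$ symbols of $[q]$, and let the decoder interpret a
string that represents no element of $[q_0]$ arbitrarily. One $q$-ary error
corrupts at most one symbol of the original code. In both cases we obtain a
code that corrects $\rho k$ errors in linear time and has
$$
   N\le k\big(1+\rho\varphi(\rho)\big),\qquad
   \varphi(\rho)=(2+\epsilon)\Big(1+(K_0+1)\log_q\frac1\rho\Big).
$$

Put $\tau=\delta/2$ and $K=3(K_0+1)$. Since $\log(2/\delta)\le2\log(1/\delta)$,
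we have $\tau\varphi(\tau)\le1-R^*\le1/2$. Choose
$\rho=\tau/(1-\tau\varphi(\tau))$. Then $\tau\le\rho\le\delta\le1/2$, so
$\varphi(\rho)\le\varphi(\tau)$ and
$$
   N\le k\big(1+\rho\varphi(\tau)\big)=\frac{k}{1-\tau\varphi(\tau)} .
$$
It follows that $k/N\ge R^*$ and $\delta N/2\le\rho k$.
\end{proof}

For all $q\ge2$ and $\delta\le1/2$ we have
$\delta(1+\log_q(1/\delta))\le2h_q(\delta)$. Taking $\epsilon=1$, we obtain a
comparison with the GV bound that is uniform in the alphabet size.

\begin{corollary}\label{cor:gv}
There is an absolute constant $K'$ such that, whenever $\delta\le1/2$ and
$K'h_q(\delta)\le1/2$, the codes of Theorem~\ref{th:main} have rate at least
$1-K'h_q(\delta)$. In particular, there are constructive binary codes of rate
$1-O(\delta\log(1/\delta))$ that are encoded, and decoded from a fraction
$\delta/2$ of errors, in linear time.
\end{corollary}

The quantizer accounts for the whole gain over (\ref{eq:bz}). Suppose that we
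took $\theta=0$ and $\cQ=\Sigma^M$. Every error would then add about
$\log(1/\rho)$ bits to the label of each of the $\Delta$ right vertices that
see it. Since $\Delta$ is of order $\log(1/\rho)$, the binary codes would
again have redundancy of order $\delta\log^2(1/\delta)$.

\section{Families of high-rate binary codes and their complexity}
\label{sect:complexity}
The table gives the order of the redundancy guaranteed for several families of
binary codes as $\delta\to0$.

\medskip
\begin{center}
\begin{tabular}{llcc}
Family & $1-R$ & Constructive & Decoding time\\[1mm]\hline
\rule{0pt}{4.5mm}Zyablov bound \cite{gur05} & $\sqrt{\delta\log(1/\delta)}$ & yes & linear\\
Multilevel codes \cite{gur05,bar05} & $\delta\log^2(1/\delta)$ & yes & linear\\
Codes on random graphs \cite{sip96} & $\delta\log(1/\delta)$ & no & linear\\
Subfield subcodes \cite{kat89} & $\delta\log(1/\delta)$ & yes & polynomial\\
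Corollary~\ref{cor:gv} & $\delta\log(1/\delta)$ & yes & linear
\end{tabular}
\end{center}
\medskip

Explicit lossless expanders \cite{cap02,gol24} also give high-rate codes with
linear-time decoding. If a graph of left degree $D$ expands all sets of
$\delta N$ left vertices losslessly, then it has at least about $D\delta N$
check vertices. To match Corollary~\ref{cor:gv} in this way one would need a
degree linear in the logarithm of the imbalance between the two parts. The
degree guaranteed in \cite{gol24} is quadratic in this logarithm. Our
construction needs no lossless expansion: every property of the graphs that we
use follows from an eigenvalue bound.

In the binary case, the local objects of Section~\ref{sect:local} act on words
whose length is polynomial in $1/\delta$. The search for them is expensive as
a function of $\delta$ but independent of $N$, and the rest of the
construction takes time polynomial in $N$. As with most expander codes of high
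rate, the constant in the linear running time grows quickly as $\delta\to0$.

Two questions remain open. The first is whether a \emph{linear} constructive
code with linear-time decoding can have redundancy $O(\delta\log(1/\delta))$.
The quantizer of Lemma~\ref{lem:Q} has no evident linear substitute. The
second is whether the constant in Corollary~\ref{cor:gv} can be lowered to
$1+o(1)$ for binary codes. The present method does not achieve this, because
spreading the errors evenly takes many more than $\log(1/\delta)$ edges per
symbol, and each edge costs a constant number of check bits per error.

\end{document}
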